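\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{standing}[theorem]{Standing assumptions}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\bH}{\mathbb H}
\newcommand{\bX}{\mathbb X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cl}{cl}
\renewcommand{\emptyset}{\varnothing}

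\title{On paradoxical dissections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A ball in $\R^n$, $n\ge 3$, can be cut into finitely many closed topological balls which reassemble into two copies of it. More generally, any two tame bodies in $\R^n$, $\bS^n$, or $\bH^n$ are scissors congruent, whatever their volumes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two polygons are scissors congruent if one can be cut into finitely many polygons which fit together to form the other. In 1963, Dubins, Hirsch, and Karush \cite{DHK} gave this notion a topological form by allowing all Jordan domains as pieces. Their definition makes sense in each of the spaces $\bX=\R^n,\bS^n,\bH^n$. By a \emph{cell} we mean a subset of $\bX$ homeomorphic to the closed unit ball of $\R^n$, by a \emph{dissection} of a set $A$ a finite family of cells with mutually disjoint interiors and union $A$, and by a \emph{motion} an orientation preserving isometry.
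\emph{Sets $A$ and $B$ in $\bX$ are \emph{scissors congruent} if there are a dissection $C_1,\ldots,C_N$ of $A$ and motions $\phi_1,\ldots,\phi_N$ for which $\phi_1C_1,\ldots,\phi_NC_N$ is a dissection of $B$.}

It is proved in \cite{DHK} that a disk is not scissors congruent to a square. At the other extreme, with arbitrary sets as pieces, Banach and Tarski \cite{BT} showed in 1924 that a ball in $\R^n$, $n\ge 3$, can be doubled. Dougherty and Foreman \cite{DF} proved that the pieces in this paradox may have the property of Baire, and that they may be open if nowhere dense sets are neglected.

In dimension two there is no such paradox with cells, not even on $\bS^2$, where the theorems of Banach--Tarski and Dougherty--Foreman both hold (Proposition \ref{prop:dim2}). In this article we show that from dimension three on, the paradox can be carried out with cells.

\begin{theorem}[Banach--Tarski paradox with cells]
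\label{thm:ball}
For $n\ge 3$, the closed unit ball in $\R^n$ is scissors congruent to the union of two disjoint closed unit balls. It is also scissors congruent to the closed ball of any radius $R\ge 1$, using at most $C(n)R^n$ cells.
\end{theorem}

At least $R^n$ cells are needed, since each of them fits in the unit ball. The roundness of the balls plays no role. We call a nonempty compact set $A\subset\bX$ a \emph{tame body} if some open neighborhood of $A$ has a PL manifold structure, not necessarily the standard one, in which $A$ is an $n$-dimensional PL submanifold. A tame body may have boundary and need not be connected. Convex bodies, compact smooth $n$-submanifolds, and their images under homeomorphisms of $\bX$ are tame bodies.

\begin{theorem}
\label{thm:main}
Let $n\ge 3$, let $\bX$ be $\R^n$, $\bS^n$, or $\bH^n$, and let $A,B\subset\bX$ be tame bodies. Then there exist cells $C_1,\ldots,C_N$ and motions $\phi_1,\ldots,\phi_N$ such that
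\begin{enumerate}
\item the cells $C_i$ form a dissection of $A$, and the cells $\phi_iC_i$ form a dissection of $B$; \label{item:dissection}
\item the spheres $\partial C_i$ are locally flat outside a compact totally disconnected set; and \label{item:flat}
\item there are sets $A_i$ with $\interior C_i\subset A_i\subset C_i$ for which $A$ is the disjoint union of the sets $A_i$ and $B$ is the disjoint union of the sets $\phi_iA_i$. \label{item:exact}
\end{enumerate}
\end{theorem}

By \eqref{item:exact}, the Banach--Tarski paradox holds in its original exact form, with each piece an open topological ball together with a part of its boundary sphere. Such pieces are contractible, locally contractible, and have the property of Baire. The proof also allows $B$ to lie in several copies of $\bX$. In particular, $\bS^n$ has a dissection whose cells, after rotations, dissect two copies of $\bS^n$.

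\begin{remark}
The tameness assumption cannot be dropped. There are cells $A\subset\R^3$ whose boundaries are nowhere locally flat \cite[Chapter 2]{DV}, and such a cell is not scissors congruent to a round ball $B$. Otherwise, by Baire's theorem, some open disk $D\subset\partial A$ lies in a sphere $\partial C_i$ and has image $\phi_iD$ contained either in $\partial B$ or in one sphere $\phi_j\partial C_j$, $j\ne i$. In both cases $D$ is collared from both sides, which is impossible. We do not know whether the pieces in Theorem \ref{thm:main} can themselves be chosen tame.
\end{remark}

Much is known about the regularity of pieces in other senses. Dekker and de Groot \cite{DG} found paradoxical decompositions of $\bS^2$ into connected and locally connected sets, and Marks and Unger \cite{MU} extended the Dougherty--Foreman theorem to all paradoxical Borel actions on Polish spaces. For bounded measurable sets with nonempty interior and equal volume in $\R^n$, $n\ge3$, Grabowski, M\'ath\'e, and Pikhurko \cite{GMP} obtained Lebesgue measurable pieces. In Laczkovich's circle squaring \cite{Laczkovich}, the pieces may be Jordan measurable and of low Borel complexity \cite{MNP,UVW}. None of these results gives pieces which are cells. To our knowledge, it was not known whether scissors congruence preserves the volume of convex bodies in dimensions $n\ge3$. See \cite{TW} for the history of the paradox and \cite{HR} for scissors congruence in the plane.

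\subsubsection*{Outline of the proof}
We fix finitely many generic motions $g_i$, each taking a part of one body into the interior of the other. For each $i$ we grow a cell $P_i$ and, simultaneously, its copy $g_iP_i$. Let $L$ be the part of $A\cup B$ not yet covered. The growth has three requirements:
\begin{enumerate}
\item the cells absorb thin walls which cut $L$ into smaller and smaller components;
\item each point of $L$ keeps many motions $g_i$ taking it to uncovered points; and
\item the corresponding cells $P_i$ can still reach that point through $L\cap g_i^{-1}L$.
\end{enumerate}
In the limit, $L$ shrinks to a totally disconnected set on which many cells meet, and this set accounts for the difference in volume.

Requirement (2) is combinatorial. As in \cite{DF} and \cite{MU}, we decide the motions at each step only on a set which is sparse in each orbit. Here this set has to contain whole walls, and we use walls meeting each orbit in at most $n$ points, as in Lindenstrauss's work on small boundaries \cite{Lindenstrauss}. The main difficulty is (3), since the walls obstruct the cells. Before a wall is absorbed, we therefore send tunnels of the cells through it. Our tunnels are a PL form of the cubical tunnels with which Pankka and Wu \cite{PW} exchange material between interlocking regions; see also \cite{DP}. The tunnels in turn occupy space that other points were going to use, and this loss is repaired in the following step.

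\subsubsection*{Organization of the article}
The motions and the walls are chosen in Section \ref{sec:motions}. Section \ref{sec:tunnels} contains the PL topology and Section \ref{sec:plans} the combinatorics. In Section \ref{sec:partial} we define the stages of the construction and state a Growth Theorem, which is proved in Section \ref{sec:growth}. In Section \ref{sec:final} we pass to the limit, prove Theorems \ref{thm:ball} and \ref{thm:main}, and discuss dimension two.

\section{Free groups of motions}
\label{sec:motions}

Until Section \ref{sec:dim2} we assume that $n\ge3$. We work in the disjoint union $M=\bX\times(\Z/s\Z)$ of $s\ge2$ copies of $\bX$, placed at infinite distance from each other, and regard $A$ and $B$ as disjoint tame bodies in $M$. We write $X=A\cup B$.

The closed $\delta$-neighborhood of a compact set $S\subset M$ is denoted by $S^\delta$. The symbols $\interior$, $\cl$, and $\partial$ refer to the topology of $M$, and $\mathring\beta$ is the manifold interior of an $(n-1)$-ball $\beta$. We often use two facts on a connected $n$-manifold, with or without boundary. First, the complement of a closed set of dimension at most one is connected and dense \cite[Theorem IV 4]{HW}. Second, every compact subset lies in a continuum.

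\subsection{Choice of the motions}

The following lemma is a standard consequence of known constructions of free groups.

\begin{lemma}
\label{lemma:generic}
There is a connected Lie group $G$ of motions, transitive on $\bX$, such that for each finite set $I$ the families $(g_i)\in G^I$ with the following properties are dense in $G^I$.
\begin{enumerate}
\item Every nontrivial reduced word in the $g_i$ has at most two fixed points.
\item Two words which do not commute in the free group have no common fixed point.
\end{enumerate}
For $\bX=\R^n$, the group $G$ contains all translations.
\end{lemma}

\begin{proof}
For $\R^n$, let $G$ be the product of the motion group of $\R^3$ and the translation group of $\R^{n-3}$. The motion group of $\R^3$ has a free subgroup of rank two, and hence of every finite rank, acting without fixed points \cite{MS}. This subgroup contains no nontrivial translation, because it has no nontrivial abelian normal subgroup. Write motions of $\R^3$ as $4\times4$ matrices. Then $\rank(w-1)=3$ holds exactly when $w$ is not a translation and has no fixed point. For each nontrivial word $w$, this rank condition thus fails only on a proper real analytic subset of $G^I$. Baire's theorem gives the claim.

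For $\bS^n$ and $\bH^n$, let $G$ be $SO(n+1)$ and $SO_0(n,1)$, respectively. Both are, up to conjugation, Zariski dense in $SO(n+1,\C)$. It suffices to have
\[
\rank(w-1)\ge n \quad\text{and}\quad \ker(u-1)\cap\ker(v-1)=0
\]
for all nontrivial words $w$ and all non-commuting words $u,v$. These are Zariski open conditions on $SO(n+1,\C)^I$. The first can be satisfied because nontrivial word maps on connected semisimple groups are dominant \cite{Borel}. The second can be satisfied because $SO(n+1)$ has a free subgroup of rank two whose stabilizers on $\bS^n$ are commutative; see \cite{Borel} or \cite[Chapter 6]{TW}. We conclude as before.
\end{proof}

We fix the constants
\begin{equation}
\label{eq:constants}
c=n+2,\qquad m=c+2^{n+2}(n+1),\qquad q=m+3c+2+2(n+1)^2.
\end{equation}

The group $G\times\Z/s\Z$ acts transitively on $M$. A \emph{patch} is a pair $K\subset O$, where $K$ is compact, $O$ is a connected relatively open subset of one of the bodies $A,B$, and some element of this group maps $\cl O$ into the interior of the other body. Choose finitely many patches whose compact sets cover $X$, and list each of them $q$ times. Perturbing the associated motions by Lemma \ref{lemma:generic}, we arrive at the following situation.

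\begin{standing}
\label{standing}
We are given a finite set $I$ of \emph{colors} and, for each $i\in I$, a patch $K_i\subset O_i$ and an element $g_i\in G\times \Z/s\Z$ such that
\begin{itemize}
\item each point of $X$ lies in $K_i$ for at least $q$ colors $i$;
\item $O_i$ lies in one of the two bodies and $g_iO_i$ in the interior of the other;
\item the $g_i$ freely generate a free group $\Gamma$, all stabilizers of $\Gamma$ on $M$ are cyclic, and only countably many points have a nontrivial stabilizer.
\end{itemize}
\end{standing}

Points with a nontrivial stabilizer are called \emph{exceptional}. The length of a reduced word $w\in\Gamma$ is denoted by $|w|$, and its \emph{first letter} is the one which acts first, that is, the rightmost one.

\subsection{Thin sets}

\begin{definition}
A compact set $\Theta\subset M$ is \emph{$t$-thin} if, for each $x\in M$, at most $t$ elements $w\in\Gamma$ satisfy $wx\in\Theta$.
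\end{definition}

\begin{lemma}[Thin walls]
\label{lemma:walls}
For each $\varepsilon>0$ there is an $n$-thin set $\Sigma\subset X$ such that every connected subset of $X\setminus\Sigma$ has diameter at most $\varepsilon$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many balls $B(z_l,\varepsilon/4)$, and consider the Banach space of families $(u_l)$ of bounded continuous real functions on $M$. Fix distinct $w_0,\ldots,w_n\in\Gamma$, indices $l_0,\ldots,l_n$, and a closed ball $D$, taken from a countable base, for which the sets $w_jD$ are mutually disjoint. The condition that the map
\[
D\to\R^{n+1},\qquad x\mapsto (u_{l_0}(w_0x),\ldots,u_{l_n}(w_nx)),
\]
omits the origin is open. It is also dense, since the coordinates can be perturbed independently and $\dim D=n$. The condition that no $u_l$ vanishes at a given exceptional point is open and dense as well.

By Baire's theorem, all these conditions hold for a family in which $u_l$ differs from $\min\{\dist(\cdot,z_l),\varepsilon\}-\varepsilon/3$ by less than $\varepsilon/12$. Then $\Sigma=X\cap\bigcup_l u_l^{-1}(0)$ is $n$-thin. If a connected subset of $X\setminus\Sigma$ meets $B(z_l,\varepsilon/4)$, then $u_l<0$ on it, and so it lies in $B(z_l,\varepsilon/2)$.
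\end{proof}

\begin{lemma}[Thin arcs]
\label{lemma:arcs}
Any finite family of paths in $M$ can be uniformly approximated by mutually disjoint arcs whose union is $1$-thin.
\end{lemma}

\begin{proof}
View the family as one map $\alpha$ on a disjoint union of intervals. For $w\in\Gamma$ and disjoint closed subintervals $T_1,T_2$ with rational endpoints, the condition $w\alpha(T_1)\cap\alpha(T_2)=\emptyset$ is open, and it is dense since $n\ge3$. The same holds for the condition that $\alpha$ omits a given exceptional point. If $\alpha$ satisfies all these conditions, then $w\alpha(t)=\alpha(t')$ implies $t=t'$ and $w=1$.
\end{proof}

\section{Tunnels}
\label{sec:tunnels}

In this section we show that a tunnel can be bypassed by short detours, and that every compact connected PL $n$-manifold is a union of $n+1$ tunnels. The PL manifolds below are subsets of $M$. Their PL structures are arbitrary, but diameters are always measured in $M$.

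\subsection{Preliminaries on PL topology}

We recall some standard facts; see \cite[Chapters 3 and 4]{RS}. Two PL $n$-balls \emph{meet in a face} if their intersection is a PL $(n-1)$-ball in the boundary of both. Their union is then a PL $n$-ball, and the following holds.
\begin{enumerate}[label=(PL\arabic*)]
\item \label{pl:shell} If PL $n$-balls $P$ and $D$ in a PL $n$-manifold without boundary meet in a face, then $P$ is mapped onto $P\cup D$ by an ambient homeomorphism with compact support in any given neighborhood of $D$.
\end{enumerate}
Let $\cT$ be a triangulation of a compact PL $n$-manifold $L$. The \emph{dual cell} $v^*$ of a vertex $v$ is its closed star in the barycentric subdivision of $\cT$.
\begin{enumerate}[label=(PL\arabic*),resume]
\item \label{pl:dual} The dual cells are PL $n$-balls which form a dissection of $L$. Two of them meet in a face if their vertices are adjacent, and are disjoint otherwise.
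\item \label{pl:sub} The cell $v^*$ meets a subcomplex only if $v$ belongs to it. If $v\in\partial L$, then $v^*\cap\partial L$ is a PL $(n-1)$-ball.
\item \label{pl:union} Every union of dual cells is a PL $n$-manifold, being a derived neighborhood of a full subcomplex.
\end{enumerate}

\subsection{Bypassing a tunnel}

The next definition adapts the one in \cite[Section 3.2]{PW}.

\begin{definition}
\label{def:tunnel}
A \emph{$\delta$-tunnel} $D$ is a finite union of PL $n$-balls of diameter less than $\delta$, called \emph{beads}, such that any two beads are disjoint or meet in a face, and the intersection graph of the beads is a tree. A \emph{base} of $D$ is either the empty set or a PL $(n-1)$-ball $\beta$ which lies in the boundary of one bead and is disjoint from the others. The \emph{free boundary} of $D$ is $\partial D\setminus\mathring\beta$.
\end{definition}

A tunnel is a PL $n$-ball. The image of a $\delta$-tunnel under a motion is a $\delta$-tunnel for the transported PL structure.

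\begin{lemma}[Tunnel-bypassing]
\label{lemma:bypass}
Let $L=L'\cup D_1\cup\cdots\cup D_k$, where $L'$ is compact, the $D_t$ are mutually disjoint $\delta$-tunnels, and $D_t\cap L'$ is the free boundary of $D_t$. Then for each continuum $R\subset L$ there is a continuum $R'$ with
\[
R\cap L'\subset R'\subset R^\delta\cap L'.
\]
\end{lemma}

\begin{proof}
No three beads have a common point. Hence, for each bead $b$, the set $b\cap L'$ is an $(n-1)$-sphere with the interiors of finitely many disjoint PL balls removed. It is nonempty, and it is connected since $n\ge3$. Two beads which meet have a common point in $L'$.

Let $R'$ be the union of $R\cap L'$ and the sets $b\cap L'$ over the beads $b$ meeting $R$. Suppose that $R'$ is split into two disjoint nonempty closed sets. Add each bead $b$ meeting $R$ to the set which contains $b\cap L'$. The enlarged sets are closed and disjoint, they cover $R$, and both meet $R$. This is a contradiction.
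\end{proof}

\subsection{Dissection into tunnels}

A compact connected PL $n$-manifold is known to be a union of $n+1$ balls with disjoint interiors; see Kobayashi and Tsukui \cite{KT}. We need these balls to be tunnels with prescribed bases.

\begin{proposition}
\label{prop:tunnel-dissection}
Let $Q$ be a compact connected PL $n$-manifold, and let $\beta_0,\ldots,\beta_n\subset\partial Q$ be mutually disjoint PL $(n-1)$-balls of diameter less than $\delta$. Then $Q$ has a dissection into $\delta$-tunnels $D_0,\ldots,D_n$, which are PL in $Q$ and have bases $\beta_0,\ldots,\beta_n$, respectively.
\end{proposition}

\begin{proof}
Fix mutually disjoint compact neighborhoods $N_k$ of the balls $\beta_k$ in $Q$, of diameter less than $\delta$. Triangulate $Q$ so finely that each $\mathring\beta_k$ contains an $(n-1)$-simplex, and that each closed vertex star together with the sets $N_k$ it meets has diameter less than $\delta$. In the barycentric subdivision $\cT$, give the barycenter of a $k$-simplex the \emph{type} $k$. We subdivide $\cT$ so that the vertices of each type induce a tree in the $1$-skeleton.

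Let $\sigma=[u_0,\ldots,u_n]$ be an $n$-simplex of $\cT$, where $u_k$ has type $k$. Subdivide $\sigma$ as the Schlegel diagram of the $(n+1)$-dimensional cross-polytope. This keeps $\partial\sigma$ unchanged, adds an interior vertex $u_k'$ of each type $k$, and produces the $n$-simplices
\[
\sigma_S=[\,u_k'\ (k\in S),\ u_k\ (k\notin S)\,],\qquad \emptyset\ne S\subset\{0,\ldots,n\}.
\]
Each $n$-simplex still has one vertex of each type. To \emph{open} an $(n-1)$-simplex which lacks the type $k$ means to subdivide it stellarly by a new vertex of type $k$. Among the vertices of type $k$, the new vertex is adjacent exactly to the one or two opposite vertices. We open at most one facet of each $n$-simplex, so the openings do not interfere with each other.

First, for each $\sigma$ and $k$, open the common facet of $\sigma_{\{k+1,k+2\}}$ and $\sigma_{\{k,k+1,k+2\}}$, with indices modulo $n+1$. These $2(n+1)$ simplices are distinct because $n+1\ge4$. This joins $u_k$ to $u_k'$ by a path of two edges. The vertices of type $k$ now induce a forest, with one component for each vertex of type $k$ in $\cT$.

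Next, suppose that two $n$-simplices of $\cT$ share a facet $\tau$. If $\tau$ has a vertex of type $k$, then their vertices of type $k$ coincide. Otherwise $\tau$ is a facet of $\sigma_{\{k\}}$ in both, and opening $\tau$ joins their vertices $u_k'$. Any two $n$-simplices of $\cT$ are connected through common facets. Hence we may open a set of such facets $\tau$ which turns each of the $n+1$ forests into a tree.

For $k<n$, there is a vertex $v_k$ of type $k$ in $\mathring\beta_k$. To obtain $v_n$, open an $(n-1)$-simplex of $\cT$ in $\mathring\beta_n$; this adds a leaf to the tree of type $n$.

By \ref{pl:dual}, the dual cells of the vertices of type $k$ form a tunnel, and these tunnels dissect $Q$. A small PL $(n-1)$-ball $\beta_k'\subset\mathring\beta_k$ around $v_k$ is a base of the $k$th tunnel. By uniqueness of regular neighborhoods in $\partial Q$ and the existence of a collar, there is a PL homeomorphism of $Q$, supported in $\bigcup_k N_k$ and preserving each $N_k$, which takes each $\beta_k'$ onto $\beta_k$. The images of the tunnels are as required.
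\end{proof}

\section{Plans}
\label{sec:plans}

If a point $x$ is given the color $i$, then both $x$ and $g_ix$ are used up. A plan records where each color may be placed next. In this section we show that a plan can be extended over any $c$-thin set without depriving the remaining points of too many colors.

\subsection{Scattered sets}

A \emph{chain} in a set $S\subset M$ is a sequence of distinct elements $w_0,w_1,\ldots$ of $\Gamma$ such that $|w_{t+1}w_t^{-1}|\le2$ for all $t$, and such that, for some $x\in M$, all points $w_tx$ lie in $S$. A compact set is \emph{scattered} if there is no infinite chain in it.

\begin{lemma}
\label{lemma:scattered}
Let $S$ be scattered.
\begin{enumerate}
\item There are $r\ge1$ and $\eta>0$ such that there is no chain with $r+1$ terms in $S^\eta$.
\item If $\Theta$ is $t$-thin for some $t$, then $S\cup\Theta$ is scattered.
\end{enumerate}
\end{lemma}

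\begin{proof}
Suppose that, for each $r$, there is a chain with $r+1$ terms in $S^{1/r}$. We may assume that $w_0=1$ in each of them. Along a subsequence, the points $x$ converge and each term $w_t$ is eventually constant. This gives an infinite chain in $S$, and proves (1). For (2), note that an infinite chain in $S\cup\Theta$ has a tail which is a chain in $S$.
\end{proof}

\subsection{Extension of plans}

Let $\cF=(F_i)_{i\in I}$ be a family of compact subsets of $M$, and write $F=\bigcup_iF_i$. The set where the color $i$ is \emph{blocked} by $\cF$ is
\[
Y_i(\cF)=g_i^{-1}\Bigl(F\cup\bigcup_{j\ne i}g_jF_j\Bigr),
\]
and we put $Y(\cF)=\bigcup_iY_i(\cF)$. Unions and neighborhoods of families are formed color by color. Since the $g_i$ are isometries,
\[
Y_i(\cF\cup\cH)=Y_i(\cF)\cup Y_i(\cH)\quad\text{and}\quad Y_i(\cF^\eta)=Y_i(\cF)^\eta.
\]

\begin{definition}
A family $\cF$ is a \emph{plan} if
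\begin{enumerate}[label=(P\arabic*)]
\item \label{p:colors} each point of $F$ lies in $F_i$ for all but at most $c$ colors $i$;
\item \label{p:blocked} each point of $M\setminus\interior F$ lies in $Y_i(\cF)$ for at most $c$ colors $i$; and
\item \label{p:scattered} $Y(\cF)$ is scattered.
\end{enumerate}
\end{definition}

The family of empty sets is a plan.

\begin{proposition}[Plan-extension]
\label{prop:extension}
Let $\cF$ be a plan and $\Theta$ a $c$-thin set. Then there is a family $\cH=(H_i)$ of compact sets, with union $H$, such that $\Theta\subset\interior H$, each point of $M$ lies in $Y_i(\cH)$ for at most $c$ colors $i$, and $\cF\cup\cH$ is a plan.
\end{proposition}

The idea is to block only those colors which point towards $\Theta$ in the Cayley tree, and to include in $H$ every point which has both old and new blocked colors.

\begin{proof}
Write $Y=Y(\cF)$. By Lemma \ref{lemma:scattered}, there are $r$ and $\eta$ such that
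\begin{enumerate}[label=(\roman*)]
\item there is no chain with $r+1$ terms in $(Y\cup\Theta)^\eta$.
\end{enumerate}
Keeping $r$ fixed, we decrease $\eta$ so that also
\begin{enumerate}[label=(\roman*),resume]
\item for each $x$, at most $c$ words $w$ with $|w|\le2r$ satisfy $wx\in\Theta^\eta$;
\item $Y\cup\bigcup_{|w|\le2r}w\Theta^\eta$ is scattered.
\end{enumerate}
Here (ii) follows from compactness, since for any $c+1$ distinct words $w$ the sets $w^{-1}\Theta$ have empty intersection, and (iii) follows from Lemma \ref{lemma:scattered}.

Let $U_i$ be the open set of points $x$ such that $\dist(wx,\Theta)<\eta$ for some reduced word $w$ with $|w|\le2r$ and first letter $g_i$. By (ii), each point lies in $U_i$ for at most $c$ colors. Put $\delta=\eta/(r+2)$, and define compact sets $Z_\ell$ and families $\cZ_\ell$ recursively by
\[
Z_0=\Theta^\delta,\qquad \cZ_\ell=(Z_\ell\setminus U_i)_{i\in I},\qquad Z_{\ell+1}=\bigl(Y\cap Y(\cZ_\ell)\bigr)^\delta.
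\]
The union of the family $\cZ_\ell$ is $Z_\ell$, since $\#I>c$.

Call the words $g_i$ and $g_j^{-1}g_i$, $j\ne i$, \emph{steps}. We show by induction on $\ell\le r$ that each $x\in Z_\ell$ has an \emph{itinerary}, by which we mean a product $w=s_\ell\cdots s_1$ of $\ell$ steps, without cancellation, such that
\[
wx\in\Theta^{(\ell+1)\delta}\quad\text{and}\quad s_t\cdots s_1x\in(Y\cup\Theta)^{(\ell+1)\delta}\quad\text{for }0\le t\le\ell.
\]
For $\ell=0$ we take the empty word. Let $\ell<r$ and $x\in Y_i(\cZ_\ell)$. Then either $sx\in Z_\ell$ for $s=g_i$, or $sx\in Z_\ell\setminus U_j$ for some $s=g_j^{-1}g_i$ with $j\ne i$. Let $w$ be an itinerary of $sx$. If $w$ is not empty, its first letter is a generator $g_k$, and in the second case $k\ne j$ because $sx\notin U_j$. Thus there is no cancellation in $ws$. In particular $x\in U_i$, and we have shown that
\begin{equation}
\label{eq:marked}
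Y_i(\cZ_\ell)\subset U_i.
\end{equation}
If moreover $x\in Y$, then $ws$ is an itinerary, with $\ell+1$ steps, of every point within distance $\delta$ of $x$. This completes the induction.

An itinerary with $r$ steps would contradict (i), so $Z_r=\emptyset$. Let $\cH=\cZ_0\cup\cdots\cup\cZ_{r-1}$. Then
\[
\Theta\cup\bigl(Y\cap Y(\cH)\bigr)\subset\interior H,
\]
and $Y_i(\cH)\subset U_i$ by \eqref{eq:marked}. Hence each point lies in $Y_i(\cH)$ for at most $c$ colors.

It remains to check that $\cF\cup\cH$ is a plan. Property \ref{p:colors} holds since $H_i=H\setminus U_i$, and \ref{p:scattered} follows from (iii). A point outside $\interior(F\cup H)$ does not lie in both $Y$ and $Y(\cH)$. So its blocked colors all come from one of the two families, and there are at most $c$ of them. This is \ref{p:blocked}.
\end{proof}

\section{Partial dissections}
\label{sec:partial}

We now define the objects which are built inductively.

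\begin{definition}[Partial dissection]
\label{def:partial}
A family $(P_i)_{i\in I}$ of cells is a \emph{partial dissection} if
\begin{enumerate}
\item the $2\,\#I$ cells $P_i$ and $g_iP_i$ lie in $X$ and have mutually disjoint interiors;
\item the cells $g_iP_i$ are mutually disjoint and lie in $\interior X$; and
\item an open neighborhood of $X$ has a PL structure in which all these cells are PL balls and the \emph{remainder}
\[
L=\cl\Bigl(X\setminus\bigcup_i(P_i\cup g_iP_i)\Bigr)
\]
is a PL $n$-submanifold.
\end{enumerate}
\end{definition}

We regard the PL structure as part of the data; it changes during the construction. By the \emph{cells} of a partial dissection we mean all $2\,\#I$ cells. They meet $L$ only in $\partial L$.

A point of $\partial P_i$ is an \emph{$i$-gate} if it lies in $\interior X$ and in no other cell. Near an $i$-gate we have $L=M\setminus\interior P_i$. Thus the $i$-gates form an open subset of $\partial L$. A set $S\subset L$ is \emph{$i$-clear} if $g_iS$ lies in $\interior X$ and meets no cell other than $g_iP_i$. In this case $g_iS\subset L$.

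\begin{lemma}[Attaching]
\label{lemma:attach}
Let $(P_i)$ be a partial dissection. Let $D_1,\ldots,D_k\subset L$ be PL $n$-balls with mutually disjoint interiors for which $\cl(L\setminus\bigcup_tD_t)$ is a PL $n$-manifold. Suppose that each $D_t$ has a color $i(t)$ such that
\begin{enumerate}
\item $D_t$ is $i(t)$-clear and meets $P_{i(t)}$ in a face, and
\item the sets $g_{i(t)}D_t$ are mutually disjoint and do not meet $D_1\cup\cdots\cup D_k$.
\end{enumerate}
Then the sets $P_i'=P_i\cup\bigcup_{i(t)=i}D_t$ form a partial dissection, whose PL structure agrees with the given one near $\bigcup_iP_i'$.
\end{lemma}

\begin{proof}
By (2), balls of the same color are disjoint, so each $P_i'$ is a PL ball. The first two conditions in Definition \ref{def:partial} follow directly from (1) and (2).

By \ref{pl:shell}, there is a homeomorphism $\psi_t$ of $M$, supported close to $D_t$, which maps $P_{i(t)}$ onto $P_{i(t)}\cup D_t$. We may assume that the conjugates $g_{i(t)}\psi_tg_{i(t)}^{-1}$ have mutually disjoint supports in $\interior X$, and that the $t$th support meets none of the new cells except $g_{i(t)}P'_{i(t)}$. The composition $\Psi$ of these conjugates is the identity near $\bigcup_iP_i'$, maps each $g_iP_i$ onto $g_iP_i'$, and hence maps $\cl(L\setminus\bigcup_tD_t)$ onto the new remainder. We transport the PL structure by $\Psi$.
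\end{proof}

\begin{definition}[Stage]
\label{def:stage}
A \emph{stage} consists of a partial dissection $(P_i)$ with remainder $L$, relatively open sets $E_i\subset L$, and a plan $\cF$ such that, with $Y_i=Y_i(\cF)$,
\begin{enumerate}[label=(S\arabic*)]
\item \label{s:inside} $P_i\subset F$ for each $i$;
\item \label{s:access} $E_i$ is $i$-clear and has finitely many components, each of which contains an $i$-gate;
\item \label{s:full} $(K_i\cap L)\setminus(F\cup Y_i)\subset E_i$ for each $i$; and
\item \label{s:many} each point of $L$ lies in $E_i\setminus(P_i\cup Y_i)$ for at least $m$ colors $i$.
\end{enumerate}
\end{definition}

The set $E_i$ is the region into which $P_i$ may still grow, and $L\cap F$ is the set to be covered in the next step. Condition \ref{s:full} prevents the losses of colors from accumulating from one step to the next.

\subsection{Existence of stages}

\begin{proposition}
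\label{prop:first-stage}
There is a stage in which $P_i$ meets $O_i$ for each $i$.
\end{proposition}

\begin{proof}
Choose non-exceptional points $p_i\in O_i\cap\interior X$ in distinct orbits. The set $\Theta=\{p_i,g_ip_i\colon i\in I\}\subset\interior X$ is $2$-thin. Proposition \ref{prop:extension}, applied to the empty plan, gives a plan $\cF$ with $\Theta\subset\interior F$ such that each point lies in $Y_i$ for at most $c$ colors.

The finite set $\Theta_i=g_i^{-1}\Theta\setminus\{p_i\}$ lies in $\interior Y_i$. Choose a continuum $R_i\subset O_i\setminus\Theta_i$ containing $K_i\setminus\interior Y_i$, the point $p_i$, and a point $z_i\notin\Theta$. Let $\delta$ be so small that the closed $\delta$-balls about the points of $\Theta$ are mutually disjoint, lie in $F\cap\interior X$, and miss the points $z_i$, and that $R_i^\delta\cap X\subset O_i$ and $\dist(R_i,\Theta_i)>2\delta$ for each $i$.

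Take a PL structure near $X$ in which $X$ is a PL submanifold. Let $P_i$ be a PL $n$-ball around $p_i$ of diameter less than $\delta$, so small that $g_iP_i$ lies in the interior of a PL $n$-ball $N_i\subset\{g_ip_i\}^\delta$. The sphere $g_i\partial P_i$ is locally flat. By the annulus theorem \cite{Moise,Kirby,Quinn}, $N_i\setminus\interior g_iP_i$ is homeomorphic to $\bS^{n-1}\times[0,1]$. Hence some homeomorphism of $N_i$, fixed on $\partial N_i$, maps a PL ball in $\interior N_i$ onto $g_iP_i$. After transporting the PL structure by these homeomorphisms, $(P_i)$ is a partial dissection.

Its cells are $\delta$-tunnels with one bead and empty base. Lemma \ref{lemma:bypass} gives continua $R_i'$ with $R_i\cap L\subset R_i'\subset R_i^\delta\cap L$. Let $E_i$ be the component of
\[
\{x\in O_i\cap L\colon\dist(x,\Theta_i)>\delta\}
\]
which contains $R_i'$. It is $i$-clear. It contains an $i$-gate, because $R_i$ joins $p_i$ to $z_i$ and thus meets $\partial P_i$. Finally, $(K_i\cap L)\setminus Y_i\subset E_i$. This gives \ref{s:full}, and also \ref{s:many} since $q-c-1\ge m$.
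\end{proof}

\subsection{Statement of the Growth Theorem}

\begin{theorem}[Growth of partial dissections]
\label{thm:growth}
Let $(P_i,E_i,\cF)$ be a stage and $\varepsilon>0$. For each color $i$ and each component $W$ of $E_i$, let $\Delta_W$ be a relatively open subset of $P_i$ containing an $i$-gate which lies in $W$. Then there is a stage $(P_i',E_i',\cF')$, with remainder $L'$, such that
\begin{enumerate}
\item \label{g:homeo} $P_i\subset P_i'$, and there is a homeomorphism $\psi_i\colon P_i\to P_i'$ which is the identity outside $\bigcup_W\Delta_W$ and satisfies $\psi_i(\Delta_W)\subset\Delta_W\cup W$ for each component $W$ of $E_i$, provided that these sets $\Delta_W$ are mutually disjoint;
\item \label{g:nested} $\cl E_i'\subset E_i$ and $L'\cap F=\emptyset$; and
\item \label{g:small} every connected subset of $X\setminus F'$ has diameter at most $\varepsilon$.
\end{enumerate}
\end{theorem}

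The next section is devoted to the proof.

\section{Growth of partial dissections}
\label{sec:growth}

We fix the data of Theorem \ref{thm:growth} and write $Y_i=Y_i(\cF)$. We also fix $\eta>0$ so small that
\begin{enumerate}[label=(\alph*)]
\item \label{eta:blocked} each point of $M\setminus\interior F$ lies in $Y_i^{2\eta}$ for at most $c$ colors;
\item \label{eta:plan} $\cF^{2\eta}$ is a plan; and
\item \label{eta:many} each point of $L$ lies in $E_i\setminus(P_i\cup Y_i^\eta)$ for at least $m$ colors.
\end{enumerate}
By compactness, \ref{eta:blocked} and \ref{eta:many} follow for small $\eta$ from \ref{p:blocked} and \ref{s:many}. Then \ref{eta:plan} follows from \ref{eta:blocked} and Lemma \ref{lemma:scattered}.

\subsection{Claims}

We first cover $L$ by small connected sets and assign colors to them. The active sets will be used to cover $L\cap F$, and the reserve sets to define $E_i'$.

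\begin{lemma}
\label{lemma:claims}
There is a finite cover of $L$ by nonempty connected relatively open sets $V$, called \emph{claims}. Each claim is either \emph{active} or \emph{reserve} and has a set of colors $J(V)\subset I$, and the following hold.
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item \label{c:all} $V\subset E_i\setminus(P_i\cup Y_i^\eta)$ for $i\in J(V)$.
\item \label{c:active} If $V$ is active, then $\#J(V)=2(n+1)$ and $V\subset F_i^\eta$ for $i\in J(V)$. Distinct active claims with a common color are disjoint, and no point lies in more than $n+1$ active claims.
\item \label{c:reserve} If $V$ is reserve, then $\#J(V)\ge q-c$ and $\cl V\subset E_i\setminus F$ for $i\in J(V)$. Moreover, $i\in J(V)$ whenever $V$ meets $K_i\setminus Y_i^{2\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{eta:many} and \ref{p:colors}, each point of the compact set $L\cap F$ lies in the relatively open set $(E_i\cap\interior F_i^\eta)\setminus(P_i\cup Y_i^\eta)$ for at least $m-c$ colors. Triangulate $L$, and let $V_\sigma$ be the open star of the barycenter of a simplex $\sigma$ in the barycentric subdivision. The active claims are the sets $V_\sigma$ which meet $F$. If the triangulation is fine enough, each of them is contained in the set above for at least $m-c=2^{n+1}\cdot2(n+1)$ colors. Two sets $V_\sigma$ and $V_\tau$ meet only if one simplex is a face of the other, and a simplex has fewer than $2^{n+1}$ proper faces. Choosing the sets $J(V_\sigma)$ in the order of increasing dimension, we obtain \ref{c:all} and \ref{c:active}.

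Suppose that $x\in L$ lies in no active claim. Then $x\notin F$. Put $J=\{i\colon x\in K_i\setminus Y_i^\eta\}$. By \ref{eta:blocked} we have $\#J\ge q-c$, and by \ref{s:full} we have $x\in E_i$ for $i\in J$. Choose a connected relatively open neighborhood $V$ of $x$, of diameter less than $\eta$, such that $\cl V\subset E_i\setminus(F\cup Y_i^\eta)$ for $i\in J$, and $V\cap K_i=\emptyset$ whenever $x\notin K_i$. With $J(V)=J$, this set satisfies \ref{c:all} and \ref{c:reserve}. Finitely many such sets complete the cover.
\end{proof}

Let $V$ be any claim, $i\in J(V)$, and let $V'$ be an active claim. By \ref{c:all}, \ref{c:active}, and the definition of $Y_i$,
\begin{equation}
\label{eq:no-conflict}
g_iV\cap V'=\emptyset\qquad\text{and}\qquad g_iV\cap g_jV'=\emptyset\quad\text{for } j\in J(V')\setminus\{i\}.
\end{equation}

\subsection{Spines and the new plan}

Let $V$ be a claim and $i\in J(V)$. Then $V$ lies in a component $W$ of $E_i$. Take a small open ball $N\subset\interior X$ around an $i$-gate in $W\cap\Delta_W$, such that $N$ meets no cell other than $P_i$, and $N\cap L\subset W$, $N\cap P_i\subset\Delta_W$. The set $N\cup(W\cap\interior L)$ is open in $M$ and connected. It thus contains a path from $N\cap\interior P_i$ to $V\cap\interior L$.

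We apply Lemma \ref{lemma:arcs} to the paths of all pairs $(V,i)$ simultaneously, and keep of each arc the part after its last visit to $P_i$. This part is the \emph{spine} of $(V,i)$. It starts at an $i$-gate in $W\cap\Delta_W$, runs otherwise in $W\cap\interior L$, and ends in $V$. The spines are mutually disjoint and their union is $1$-thin.

Let $\gamma_i$ be the union of the spines of color $i$, and put
\[
\Theta=\bigcup_i(\gamma_i\cup g_i\gamma_i)\qquad\text{and}\qquad\Theta_i=g_i^{-1}(\Theta\setminus g_i\gamma_i).
\]
For each $x\in M$, the set $\{v\in\Gamma\colon vx\in\Theta\}$ is either empty or of the form $\{w,g_jw\}$ with $wx\in\gamma_j$. This has the following consequences.
\begin{itemize}
\item The set $\Theta$ is $2$-thin, and the $2\,\#I$ sets $\gamma_i$ and $g_i\gamma_i$ are mutually disjoint.
\item Each $\Theta_i$ is a finite union of arcs and meets no spine.
\item The sets $g_i^{-1}\Theta$ are mutually disjoint, since $|w|$ and $|g_jw|$ have different parities.
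\end{itemize}

Let $\Sigma$ be given by Lemma \ref{lemma:walls}. Then $\Theta\cup\Sigma$ is $c$-thin. We apply Proposition \ref{prop:extension} to this set and the plan $\cF^{2\eta}$, and define
\[
\cF'=\cF^{2\eta}\cup\cH,\qquad Y_i'=Y_i(\cF').
\]
Since $\Sigma\subset F'$, conclusion \eqref{g:small} of Theorem \ref{thm:growth} holds. By \ref{eta:blocked},
\begin{equation}
\label{eq:2c}
\text{each point outside $F$ lies in $Y_i'$ for at most $2c$ colors.}
\end{equation}

Fix an open set $S$ with $\Theta\subset S\subset F'$ for which the sets $g_i^{-1}S$ are mutually disjoint. When the spines are thickened, the color $i$ may be lost in $g_i^{-1}S$. To allow for this, we replace each claim by several copies having fewer colors.

\begin{definition}
A \emph{lot} $a$ is a pair $(V_a,J_a)$ of the following kind. For each active claim $V$, split $J(V)$ into two sets $J',J''$ of $n+1$ colors; the pairs $(V,J')$ and $(V,J'')$ are the \emph{active lots}. The \emph{reserve lots} are the pairs $(V,J(V)\setminus\{j\})$, where $V$ is a reserve claim and $j\in J(V)$.
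\end{definition}

Choose compact sets $C(V)\subset V$ which still cover $L$, and define the \emph{core} of a lot by
\[
C_a=C(V_a)\setminus\bigcup_{i\in J_a}g_i^{-1}S.
\]

\begin{lemma}
\label{lemma:cores}
The cores cover $L$. Each point of $(K_i\cap L)\setminus(F'\cup Y_i')$ lies in the core of a reserve lot $b$ with $i\in J_b$.
\end{lemma}

\begin{proof}
The first statement holds because each point lies in at most one set $g_j^{-1}S$. For the second, let $x\in C(V)$ be such a point. Active claims lie in $F'$, so $V$ is reserve, and $i\in J(V)$ by \ref{c:reserve}. Since $g_i^{-1}S\subset Y_i'$, we have $x\notin g_i^{-1}S$. So $x$ lies in the core of a lot $(V,J(V)\setminus\{j\})$ with $j\ne i$.
\end{proof}

\subsection{Tentacles}

We now thicken the spines. This brings gates of the right colors into every lot.

\begin{lemma}
\label{lemma:tentacles}
There are mutually disjoint tunnels in $S$, one for each spine, called \emph{tentacles}, with the following properties.
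\begin{enumerate}
\item A tentacle of color $i$ lies in a component $W$ of $E_i$ and meets $P_i$ in a face contained in $\Delta_W$.
\item Attaching the tentacles as in Lemma \ref{lemma:attach} gives a partial dissection $(\widetilde P_i)$, with remainder $\widetilde L$.
\item For each lot $a$ there is a connected relatively open set $U_a\subset\widetilde L$ with $C_a\cap\widetilde L\subset U_a\subset V_a$. For $i\in J_a$, the set $U_a$ is $i$-clear and contains an $i$-gate, both with respect to $(\widetilde P_j)$, and $C_a\cap\widetilde P_i=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each lot $a$, the set $V_a\setminus\bigcup_{i\in J_a}\Theta_i$ is a connected manifold. Choose in it a continuum $R_a$ containing $C_a$, the endpoints in $V_a$ of the spines of the pairs $(V_a,i)$, $i\in J_a$, and a point $z_a\notin\Theta$. Let $\delta>0$ be so small that the closed $\delta$-neighborhoods of the arcs of $\Theta$ are mutually disjoint, lie in $S$, and miss the points $z_a$, and that
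\[
R_a^\delta\cap L\subset V_a\quad\text{and}\quad\dist(R_a,\Theta_i)>2\delta\quad\text{for all $a$ and $i\in J_a$}.
\]

Let $\gamma\subset W$ be a spine of color $i$. There is a PL arc in $W\cap\interior\gamma^\delta$ with the same endpoints which meets $\partial L$ only at its initial point. Take a fine triangulation of $L$ in which these PL arcs are full subcomplexes, and let the tentacle $T$ of $\gamma$ be the union of the dual cells of the vertices of its arc. By \ref{pl:dual} and \ref{pl:sub}, $T$ is a $\delta$-tunnel in $W\cap\gamma^\delta$ with base $T\cap\partial L=T\cap P_i\subset\Delta_W$, and this base consists of $i$-gates. By \ref{pl:union}, \ref{s:access}, and the choice of $\delta$, Lemma \ref{lemma:attach} applies. This proves (1) and (2).

The tentacles $T$ and their images $g_iT$ are mutually disjoint. Each lies in $\interior X$ and meets only the cell to which it is attached, so it meets $\widetilde L$ in its free boundary. Lemma \ref{lemma:bypass} gives continua $R_a'$ with $R_a\cap\widetilde L\subset R_a'\subset R_a^\delta\cap\widetilde L$. Let $U_a$ be the component of
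\[
\{x\in V_a\cap\widetilde L\colon\dist(x,\Theta_i)>\delta\text{ for all } i\in J_a\}
\]
containing $R_a'$. Then $C_a\cap\widetilde L\subset U_a$.

Let $i\in J_a$. We have $U_a\subset E_i$, and $g_iU_a$ misses $(\Theta\setminus g_i\gamma_i)^\delta$. This neighborhood contains all the tentacles and the images of the tentacles of colors other than $i$. Thus $U_a$ is $i$-clear. The continuum $R_a$ meets the tentacle $T$ of $(V_a,i)$ and contains $z_a\notin T$, so it contains a point of $T\cap\widetilde L$. This point is an $i$-gate in $U_a$. Finally, $C_a$ misses $P_i$ by \ref{c:all}, and it misses the tentacles of color $i$ because they lie in $g_i^{-1}S$.
\end{proof}

\subsection{Blocks}

From now on, PL notions and gates refer to $(\widetilde P_i)$. The letter $a$ denotes active lots and the letter $b$ reserve lots. We cut out of $\widetilde L$ one connected block for each active lot, while keeping a connected set in each reserve lot.

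\begin{lemma}
\label{lemma:blocks}
There are $\delta>0$, compact connected PL $n$-submanifolds $Q_a\subset U_a$ with mutually disjoint interiors, and continua $\widehat R_b$ such that
\begin{enumerate}
\item \label{b:rest} $\widehat L=\cl(\widetilde L\setminus\bigcup_aQ_a)$ is a PL $n$-manifold and equals $\bigcup_b\widehat R_b$;
\item \label{b:bases} for each $a$, the sets $Q_a\cap\widetilde P_i$, $i\in J_a$, are mutually disjoint PL $(n-1)$-balls in $\partial Q_a$ of diameter less than $\delta$; and
\item \label{b:reserve} $C_b\cap\widehat L\subset\widehat R_b$ and $\widehat R_b^\delta\cap\widetilde L\subset U_b$, and for each $i\in J_b$ the set $\widehat R_b$ contains an $i$-gate which lies in no $Q_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since gates form open subsets of $\partial\widetilde L$, we can choose mutually distinct $i$-gates $p_{a,i}\in U_a$ for $i\in J_a$ and $p_{b,i}\in U_b$ for $i\in J_b$. For each $b$, choose a continuum in $U_b$ containing $C_b\cap\widetilde L$ and the points $p_{b,i}$. Given a triangulation $\cT$ of $\widetilde L$, let $N_b$ be the union of the closed simplices which meet this continuum. We take $\cT$ so fine that $N_b\subset U_b$ for each $b$, and that each $n$-simplex meeting $C_a$ lies in $U_a\setminus\bigcup_{i\in J_a}\widetilde P_i$. Fix $\delta$ with $N_b^{2\delta}\cap\widetilde L\subset U_b$ for all $b$, and put $N=\bigcup_bN_b$.

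By Lemma \ref{lemma:cores}, each $n$-simplex not contained in $N$ meets an active core $C_a$; assign it to one such $a$. Assign each lower dimensional simplex not contained in $N$ to the lot of one of the $n$-simplices containing it.

For each $a$, choose a compact connected one-dimensional polyhedron $\Lambda_a\subset U_a$ which meets the interior of every $n$-simplex assigned to $a$ and satisfies $\Lambda_a\cap\partial\widetilde L=\{p_{a,i}\colon i\in J_a\}$. Since $n\ge3$, these polyhedra can be made mutually disjoint by general position. Put $\Lambda=\bigcup_a\Lambda_a$ and
\begin{align*}
\Omega_a&=\Lambda_a\cup\bigl((\text{union of the open simplices assigned to }a)\setminus\Lambda\bigr),\\
\Omega_b&=N_b\setminus\Lambda.
\end{align*}
The sets $\Omega_a$, together with $\bigcup_b\Omega_b=N\setminus\Lambda$, form a partition of $\widetilde L$.

These sets are connected. Indeed, if an $n$-simplex $\sigma$ is assigned to $a$, then $\interior\sigma\setminus\Lambda$ is connected and dense in $\sigma$. Hence $\Omega_a\cap\sigma$ is connected, and it meets $\Lambda_a$. Thus $\Omega_a$ is connected. Similarly, the open simplices whose closures meet the continuum chosen for $b$ form a connected open subset of $\widetilde L$ which is dense in $N_b$. It remains connected and dense when $\Lambda$ is removed, so $\Omega_b$ is connected.

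Let $\cT_1$ be a fine subdivision of $\cT$ in which $\Lambda$, the chosen gates, and the sets $\widetilde P_i\cap\widetilde L$ are subcomplexes. For a union $\Omega$ of open simplices of $\cT_1$, let $\Omega^*$ be the union of the dual cells of their barycenters, taken with respect to the barycentric subdivision of $\cT_1$. By \ref{pl:union}, $\Omega^*$ is a PL $n$-manifold, and by \ref{pl:dual} it is connected if $\Omega$ is. We put
\[
Q_a=\Omega_a^*\qquad\text{and}\qquad\widehat R_b=\Omega_b^*.
\]
Then $\widehat L=(N\setminus\Lambda)^*$, which gives \eqref{b:rest}. If $\cT_1$ is fine enough, then $Q_a\subset U_a$ and $\widehat R_b\subset N_b^\delta$.

For $i\in J_a$ we have $\Omega_a\cap\widetilde P_i=\{p_{a,i}\}$. By \ref{pl:sub}, and for $\cT_1$ fine enough, $Q_a\cap\widetilde P_i$ is the intersection of the dual cell of $p_{a,i}$ with $\partial\widetilde L$, and \eqref{b:bases} follows. By \ref{pl:sub} again, $N_b\cap\widehat L\subset\widehat R_b$, and the vertices $p_{b,i}\in\Omega_b$ lie in no $Q_a$. This gives \eqref{b:reserve}.
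\end{proof}

\subsection{The new stage}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
By Proposition \ref{prop:tunnel-dissection}, each block $Q_a$ has a dissection into $\delta$-tunnels $D_{a,i}$, $i\in J_a$, where $D_{a,i}$ has the base $Q_a\cap\widetilde P_i$. The tunnel $D_{a,i}$ meets $\widetilde P_i$ in a face, and it is $i$-clear since it lies in $U_a$. By \eqref{eq:no-conflict}, its image $g_iD_{a,i}$ meets no block and no image of a tunnel of another color. Two tunnels of the same color come from distinct active claims, so they are disjoint by \ref{c:active}. Thus Lemma \ref{lemma:attach} applies and gives a partial dissection
\[
P_i'=\widetilde P_i\cup\bigcup_{a\colon i\in J_a}D_{a,i}.
\]

Let $L'$ be its remainder. Then $\widehat L$ is the union of $L'$ and the mutually disjoint $\delta$-tunnels $g_iD_{a,i}$, each of which meets $L'$ in its free boundary. By Lemmas \ref{lemma:bypass} and \ref{lemma:blocks}, the set $\widehat R_b\cap L'$ lies in a single component $U_b'$ of $U_b\cap L'$. The sets $U_b'$ are relatively open in $L'$ and cover it. We define
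\[
E_i'=\bigcup_{b\colon i\in J_b}U_b'.
\]
Since $U_b'\subset V_b$, conclusion \eqref{g:nested} follows from \ref{c:reserve}. We check that $(P_i',E_i',\cF')$ is a stage.

\smallskip\noindent\ref{s:inside}
We have $P_i\subset F$, the tentacles lie in $S$, and the blocks lie in $F^\eta$. All these sets are contained in $F'$.

\smallskip\noindent\ref{s:access}
Let $i\in J_b$. The set $U_b$ is $i$-clear for $(\widetilde P_j)$. By \eqref{eq:no-conflict}, $g_iU_b$ meets no block and no set $g_jD_{a,j}$ with $j\ne i$. So $U_b'$ is $i$-clear for $(P_j')$. The $i$-gate in $\widehat R_b$ given by Lemma \ref{lemma:blocks} lies in no block. It lies in no set $g_jD_{a,j}$ either, since $D_{a,j}$ is $j$-clear. Hence it is an $i$-gate of $(P_j')$ and belongs to $U_b'$.

\smallskip\noindent\ref{s:full}
By Lemma \ref{lemma:cores}, a point of $(K_i\cap L')\setminus(F'\cup Y_i')$ lies in $C_b$ for some $b$ with $i\in J_b$, and $C_b\cap L'\subset\widehat R_b\cap L'\subset E_i'$.

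\smallskip\noindent\ref{s:many}
A point $x\in L'$ lies in some $U_b'$, and thus in $E_i'$ for at least $q-c-1$ colors. Since $x\notin F$, it lies in no $P_i$, and by \eqref{eq:2c} it lies in $Y_i'$ for at most $2c$ colors. It lies in at most one tentacle and at most $n+1$ active claims, hence in $P_i'$ for at most $1+2(n+1)^2$ colors. By \eqref{eq:constants}, at least $m$ colors remain.

\smallskip
It remains to prove \eqref{g:homeo}. The tunnel $D_{a,i}$ lies in $V_a\subset E_i\setminus P_i$, so its base lies in a tentacle of color $i$. Such a tentacle, together with the tunnels attached to it, is a PL ball which lies in one component $W$ of $E_i$ and meets $P_i$ in a face contained in $\Delta_W$. For fixed $i$ these balls are mutually disjoint. We apply \ref{pl:shell} to them, using mutually disjoint neighborhoods whose intersections with $P_i$ lie in the respective sets $\Delta_W$, and restrict the composition to $P_i$. This is the homeomorphism $\psi_i$.
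\end{proof}

\section{Paradoxical dissections}
\label{sec:final}

\subsection{Proof of the Main Theorem}

We iterate the Growth Theorem. The limits are cells for the same reason as in the construction of Alexander's horned ball \cite{Alexander}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathbb B$ be the closed unit ball of $\R^n$. We construct stages $(P_{i,k},E_{i,k},\cF_k)$, with remainders $L_k$, and homeomorphisms $f_{i,k}\colon\mathbb B\to P_{i,k}$, starting at $k=0$ from Proposition \ref{prop:first-stage}.

Given the $k$th stage, choose the sets $\Delta_W$ for the components $W$ of $E_{i,k}$ mutually disjoint and so small that $\Delta_W$ and $f_{i,k}^{-1}\Delta_W$ have diameter less than $2^{-k}$. Apply Theorem \ref{thm:growth} with $\varepsilon=2^{-k}$, and put $f_{i,k+1}=\psi_{i,k}\circ f_{i,k}$. By that theorem and \ref{s:inside},
\begin{equation}
\label{eq:limit}
P_{i,k+1}\setminus P_{i,k}\subset E_{i,k}\qquad\text{and}\qquad L_{k+1}\cap P_{i,k}=\emptyset,
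\end{equation}
and the components of $L_{k+2}$ have diameter at most $2^{-k}$. In particular,
\[
Z=\bigcap_kL_k
\]
is compact and totally disconnected.

Each component $W'$ of $E_{i,k+1}$ has its closure in a component $W$ of $E_{i,k}$. An $i$-gate in $W'$ does not lie in $P_{i,k}$, by \eqref{eq:limit}. By Theorem \ref{thm:growth}\eqref{g:homeo}, it therefore lies in $\psi_{i,k}(\Delta_W)\setminus P_{i,k}$, which is relatively open in $P_{i,k+1}$. In the construction we may thus also require that
\begin{equation}
\label{eq:nested}
\Delta_{W'}\subset\psi_{i,k}(\Delta_W)\setminus P_{i,k}\subset W.
\end{equation}

\subsubsection*{Cells}
Fix $i$ and omit it from the notation. For a component $W$ of $E_k$, write $\Omega_W=f_k^{-1}\Delta_W\subset\mathbb B$. These sets are mutually disjoint for fixed $k$, and $\Omega_{W'}\subset\Omega_W$ by \eqref{eq:nested}. For $l\ge k$, it follows that $f_l=f_k$ outside $\bigcup_W\Omega_W$ and that $f_l(\Omega_W)\subset\Delta_W\cup W$. The diameters of the sets $\Delta_W\cup W$ tend to zero uniformly as $k\to\infty$. Hence $f_k$ converges uniformly to a continuous map $f$ of $\mathbb B$ onto $\cl\bigcup_kP_k$.

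We show that $f$ is injective. Call $t\in\mathbb B$ \emph{singular} if for every $k$ it lies in $\Omega_{W_k}$ for some component $W_k$ of $E_k$. At any two non-singular points, $f$ agrees with the injective map $f_k$ for large $k$. So $f$ maps the non-singular points injectively into $\bigcup_kP_k$. If $t$ is singular, then $\cl W_{k+1}\subset W_k$ and $f_{k+1}(t)\in W_k$ for all $k$. Hence $f(t)\in\bigcap_kW_k\subset Z$, and $Z$ is disjoint from $\bigcup_kP_k$ by \eqref{eq:limit}. Distinct singular points have distinct components $W_k$ for large $k$, since $\diam\Omega_{W_k}<2^{-k}$. Their images are therefore distinct. We conclude that
\[
P_i=\cl\bigcup_kP_{i,k}
\]
is a cell for each color $i$.

\subsubsection*{Dissection}
The closed set $L_k$ contains $E_{i,k}$ and $g_iE_{i,k}$. By \eqref{eq:limit}, the cells $P_i$ and $g_iP_i$ agree with $P_{i,k}$ and $g_iP_{i,k}$, respectively, in the open set $M\setminus L_k$. Thus they lie in $X$, cover $X\setminus Z$, and have boundaries which are locally flat outside $Z$. No two of them have a common interior point outside $Z$. Since $Z$ is nowhere dense in $X$, these $2\,\#I$ cells form a dissection of $X$.

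As $P_i$ is connected and meets $O_i$, one of the cells $P_i$, $g_iP_i$ lies in $A$ and the other in $B$. Let $C_i$ be the one in $A$, and let $\phi_i$ be $g_i$ or $g_i^{-1}$ accordingly. This proves \eqref{item:dissection} and \eqref{item:flat}, with $N=\#I$.

\subsubsection*{Exact partition}
Let $\Pi$ be the union of the boundaries of the cells $P_i$ and $g_iP_i$. It is the complement in $X$ of the union of their interiors. We construct an injection $h\colon\Pi\to\Pi$ of the form
\begin{equation}
\label{eq:h}
h(x)=g_{i(x)}x,\qquad\text{where } x\in\partial P_{i(x)}.
\end{equation}

Suppose first that $x\in\Pi\setminus Z$, say $x\notin L_k$. Then $x$ lies in some $P_{i,k}$. Otherwise a neighborhood of $x$ in $X$ would be covered by the mutually disjoint cells $g_jP_{j,k}\subset\interior X$, and $x$ would be an interior point of one of them. We let $i(x)$ be such a color $i$. The sets $\bigcup_kg_iP_{i,k}$ are mutually disjoint, so $h$ is injective on $\Pi\setminus Z$.

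Suppose next that $x\in Z$. By \ref{s:many}, there are two colors $i$ for which $x\in E_{i,k}$ for all $k$; fix two of them. For these colors $x\in P_i$, since the component of $E_{i,k}$ containing $x$ meets $P_{i,k}$ and shrinks to $x$. In particular $x\in\Pi$. Moreover, $g_ix$ lies in no cell $g_jP_{j,k}$. For $j\ne i$ this holds since $E_{i,k}$ is $i$-clear, and for $j=i$ it follows from \eqref{eq:limit}. Thus $g_ix\notin h(\Pi\setminus Z)$.

Consider the Schreier graph with vertex set $M$ and an edge from $x$ to $g_ix$ for each pair $(x,i)$. The fundamental groups of its components are stabilizers, and hence cyclic. So each finite subgraph has at most as many edges as vertices. The colors fixed at the points of a finite set $Z_0\subset Z$ give $2\,\#Z_0$ distinct edges, which therefore have at least $\#Z_0$ terminal vertices. By Hall's marriage theorem for families of finite sets, we can choose $i(x)$ among the two colors at each $x\in Z$ so that $h$ is injective on $Z$. This gives \eqref{eq:h}.

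The injection $h$ interchanges the two bodies. Its orbits are thus even cycles, one-sided infinite paths, or two-sided infinite paths. Hence $\Pi$ is the disjoint union of $\Pi_0$ and $h(\Pi_0)$ for some $\Pi_0\subset\Pi$. Put
\[
P_i^\circ=\interior P_i\cup\{x\in\Pi_0\colon i(x)=i\}.
\]
The sets $P_i^\circ$ and $g_iP_i^\circ$ form a partition of $X$. Taking for $A_i$ the one which lies in $A$, we obtain \eqref{item:exact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Only the number of cells remains to be estimated. It equals $q$ times the number of patches chosen in Section \ref{sec:motions}, and $q$ depends only on $n$. Let $A$ and $B$ be balls of radii $1$ and $R$. For a point $z$ of either body, the intersections of that body with the closed ball $\cl B(z,1/4)$ and the open ball $B(z,1/2)$ form a patch. The two bodies are covered by $C(n)R^n$ such patches.
\end{proof}

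\subsection{Dissections in dimension two}
\label{sec:dim2}

Surfaces admit no paradoxical dissections, although the boundaries of the cells may have positive area. The argument is elementary, and we claim no novelty for it; compare \cite{DHK} for the plane.

\begin{proposition}
\label{prop:dim2}
Let $A$ and $B$ be scissors congruent subsets of $\R^2$, $\bS^2$, or $\bH^2$ whose boundaries have zero area. Then $A$ and $B$ have the same area.
\end{proposition}

\begin{proof}
Let $C_1,\ldots,C_N$ be a dissection of $A$. Three of the cells have at most two common points. Otherwise, joining an interior point of each to three common boundary points, we would embed the graph $K_{3,3}$ in $\bS^2$. A point of $\interior A\cap\partial C_i$ lies on the boundary of another cell. Hence almost every point of $A$ lies either in the interior of exactly one cell or on the boundaries of exactly two. Therefore
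\[
\operatorname{area}(A)=\sum_{i=1}^N\Bigl(\operatorname{area}(\interior C_i)+\tfrac12\operatorname{area}(\partial C_i)\Bigr).
\]
The right side does not change when the cells are moved.
\end{proof}

The same formula holds in any dimension if the points common to three cells form a null set. So whenever two convex bodies of different volumes are scissors congruent, three cells in one of the two dissections must share a set of positive volume.

\end{document}
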